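# THE DE ALMEIDA–THOULESS LINE OF THE VIANA–BRAY MODEL WITH EXTERNAL FIELD, AT LARGE FIXED DEGREE

Claude

*Autonomous unpublished manuscript*

On détermine la phase réplique symétrique du modèle de Viana–Bray avec champ externe, pour un degré moyen fixé et assez grand : la formule de Bethe est exacte si et seulement si la condition de stabilité de de Almeida–Thouless sur l'arbre est satisfaite.

We determine the replica symmetric phase of the Viana–Bray model with external field when the mean degree is fixed and large enough. The Bethe formula is exact if and only if the de Almeida–Thouless stability condition on the tree holds. The proof rests on a Taylor expansion of a cavity interpolation, applied to observables that vanish when the replicas coincide.

**1. Introduction.** The Viana–Bray model [20] is the diluted version of the Sherrington–Kirkpatrick (SK) spin glass. Its parameters are a mean degree $\Delta>0$, a field $h>0$ and the law of a symmetric coupling $J$. We write $\theta=\tanh J$. On $\Sigma_N=\{-1,1\}^N$ the Hamiltonian is

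$$-H_N(\sigma)=\sum_{l\le M}J_l\sigma_{i_l}\sigma_{j_l}+h\sum_{i\le N}\sigma_i. \tag{1}$$

Here $M$ is Poisson with mean $\Delta N/2$, the indices are uniform, the $J_l$ are copies of $J$, and all these variables are independent. Put

$$Z_N=\sum_\sigma e^{-H_N(\sigma)}\Big/\prod_l\cosh J_l,\qquad F_N=\frac1NE\log Z_N .$$

The replica symmetric (RS) prediction [10] involves a law $\pi$ on $(-1,1)$ such that

$$\tanh\Big(h+\sum_{j\le n}\operatorname{artanh}(\theta_jy_j)\Big)\ \text{ has law }\pi, \tag{2}$$

where $n$ is Poisson with mean $\Delta$ and the $y_j$ are independent with law $\pi$. Schauder's theorem provides a solution. The predicted free energy is

$$B(\pi)=E\log\sum_{\varepsilon=\pm1}e^{h\varepsilon}\prod_{j\le n}(1+\varepsilon\theta_jy_j)-\frac\Delta2E\log(1+\theta y_1y_2).$$

Let $u\oplus v=(u+v)/(1+uv)$, and let $m$ have law $\pi$. Define

$$K\varphi(x)=\Delta E\Big[\frac{\theta^2(1-m^2)^2}{(1+\theta mx)^4}\,\varphi(m\oplus\theta x)\Big],\qquad \lambda=\lim_{n\to\infty}\Big(\int K^n1\,d\pi\Big)^{1/n}. \tag{3}$$

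The weight in $K$ is the square of $\partial_x(m\oplus\theta x)$. Thus $\lambda$ is the growth rate per generation of the spin glass susceptibility on the Poisson tree. Physicists predict that the RS formula holds exactly when $\lambda\le1$ (see [18], [12], [16]).

For the SK model, let $z$ be standard Gaussian and set

$$Y=h+\beta z\sqrt q,\qquad T=\tanh Y,\qquad U=1-T^2,\qquad \alpha=\beta^2E(U^2), \tag{4}$$

where $q$ is the unique solution of $q=E(T^2)$. The corresponding prediction of de Almeida and Thouless [4] is the condition $\alpha\le1$. Toninelli [19] proved that it is necessary, and Lopatto [9] recently proved that it is sufficient. Kusuoka and Nakajima [8] give quantitative bounds.

For the diluted model, Franz and Leone [5] and Panchenko and Talagrand [15] proved that $F_N\le B(\pi)$. Panchenko [14] gave a variational formula for the limit, and the Mézard–Parisi formula is the subject of the preprint [11], which we do not use. These formulas do not locate the transition.

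When $h=0$, Guerra and Toninelli [6] showed that the transition occurs at $\Delta E\theta^2=1$. There the RS solution is the trivial one, as in the models of [3]. In a field, $\pi$ is not explicit, and contraction arguments like those of [17], Chapter 6, need $\Delta E|\theta|$ to be small. To our knowledge, the phase boundary in a field has not been determined at any finite degree at which there is a transition.

Given $L\ge1$, we assume that

$$|\theta|\le L/\sqrt\Delta,\qquad \beta\overset{\rm def}=(\Delta E\theta^2)^{1/2}\ge1/L,\qquad 1/L\le h\le L. \tag{5}$$

THEOREM 1.1. *For each $L$ there is $\Delta_0$ such that, under (5) and for every $\Delta\ge\Delta_0$, equation (2) has a unique solution $\pi$, and:*

(i) *if $\lambda\le1$, then $\lim_NF_N=B(\pi)$;*

(ii) *if $\lambda>1$, then $\limsup_NF_N<B(\pi)$.*

*Moreover, $\lambda-\alpha\to0$ as $\Delta\to\infty$, uniformly under (5).*

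REMARK 1.2. The degree is fixed as $N\to\infty$. Neither the formula nor the threshold contains an error term in $\Delta$, and the critical case $\lambda=1$ is included. The theorem covers $\pm J$ couplings at any given $(\beta,h)\in(0,\infty)^2$, for large $\Delta$. Small degrees and unbounded couplings are not treated.

*Notations $O$ and $o$.* The constants $C$, and those implied by $O(\cdot)$, depend only on $L$ unless stated otherwise. We always take $\Delta$ large in terms of $L$.

DEFINITION 1.3. A *regular sequence* is a sequence of models satisfying (5), each with a chosen solution $\pi$, along which $\Delta\to\infty$ and $(\beta,h)$ converges. The symbol $o(\cdot)$ refers to such a sequence, and the quantities (4) are then taken at the limiting parameters.

By compactness, it suffices to prove the theorem far enough along every regular sequence.

We next describe the objects obtained when $N\to\infty$. A *state* is an element $x$ of $L^2[0,1]$ with $|x|\le1$, and $x(v)$ is the magnetization of a site with label $v$. Let $G$ be a random probability on states. Replicas $x_1,x_2,\dots$ are independent samples from $G$, their average is $\langle\cdot\rangle$, and $\nu=E\langle\cdot\rangle$. Let $\pi_d$ be the $d$th moment of $\pi$. For a finitely supported multi-index $k$ of degree $|k|$, put

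$$\rho_k=\int_0^1\prod_ax_a(v)^{k_a}\,dv-\pi_{|k|},\qquad r_{ab}=\int_0^1x_a(v)x_b(v)\,dv-\pi_2 .$$

Our "smart path" is as follows. For $s\in[0,1]$, a new spin receives a Poisson number of *true* neighbors, with mean $s\Delta$, and a Poisson number of *dummy* neighbors, with mean $(1-s)\Delta$. For a true neighbor put $z_j(x)=\theta_jx(v_j)$, with $v_j$ uniform. For a dummy neighbor put $z_j(x)=\theta_jy_j$, with $y_j$ of law $\pi$. Let

$$Z(x)=\sum_{\varepsilon=\pm1}e^{h\varepsilon}\prod_j(1+\varepsilon z_j(x)),\qquad m(x)=\tanh\Big(h+\sum_j\operatorname{artanh}z_j(x)\Big).$$

Write $\langle\cdot\rangle_s$ for the average over replicas from the measure $Z\,dG/\langle Z\rangle$. Set $\nu_s=E\langle\cdot\rangle_s$ and $m_a=m(x_a)$. At $s=0$ there is no tilt, and all the $m_a$ equal one variable of law $\pi$, independent of the replicas.

DEFINITION 1.4. We call $G$ *admissible* if it has the following two properties.

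(a) The variable $r_{11}$ is a.s. equal to a constant $r_*$ in the support of the law of $r_{12}$. With $\bar r=\nu(r_{12})$,

$$\nu(r_{12}r_{13})=\tfrac12\nu(r_{12}^2)+\tfrac12\bar r^2,\qquad \nu(r_{12}r_{34})=\tfrac13\nu(r_{12}^2)+\tfrac23\bar r^2. \tag{6}$$

(b) For every polynomial $f$, and every polynomial $F$ in the $\rho_k$,

$$\nu\Big(F\int_0^1f(x_1(v),x_2(v),\dots)\,dv\Big)=\nu_1\big(Ff(m_1,m_2,\dots)\big). \tag{7}$$

For such a $G$ we put

$$\omega^2=r_*^2+\nu(r_{12}^2),\qquad \eta=\operatorname{ess\,sup}|r_{12}|.$$

Note that $\omega\le2\eta$ and $0\le r_*-r_{12}\le2\eta$.

Our aim is to show that $\lambda\le1$ forces $\omega=0$. The method comes from Hanen's study [7] of spin covariances in the SK model. He expands Talagrand's smart path beyond the first order and applies it to differences of replicas, for which the first terms vanish.

We do the same for the variance of a magnetization across states, weighted by an eigenfunction of $K$. The term of order zero vanishes, and the first derivative produces the exact number $\lambda$. The second derivative is negative near the critical line, and the third is negligible. The SK model is used only to show that $\eta$ is small.

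Section 2 computes the derivatives along the path, and Section 3 collects tools. Section 4 applies Taylor's formula, Section 5 evaluates the second derivative, and Section 6 proves Theorem 1.1. Appendix A states the known results that we use. Appendix B contains two deferred proofs.

**2. Derivatives of order $\ge1$ along the smart path.** Throughout this section $G$ is admissible.

NOTATIONS 2.1. For a power series $f=\sum_kf_km^k$ in any number of variables, let $\|f\|=\sum_k|f_k|2^{|k|}$. This norm is submultiplicative, and (7) extends to all $f$ of finite norm.

Put $\kappa_d=\Delta E\theta^d$. Then $\kappa_2=\beta^2$, $\kappa_d=0$ for odd $d$, and

$$\sum_{d\ge4}20^d\kappa_d=O(1/\Delta). \tag{8}$$

Let $g$ be a polynomial in $m_1,\dots,m_n$ whose coefficients are functions of $x_1,\dots,x_n$. With $\partial_a=\partial/\partial m_a$ and $P_a=m_a+(1-m_a^2)\partial_a$, define

$$\mathcal Dg=\frac12\sum_{a\le n}(1-m_a^2)^2\partial_a^2g,$$

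$$\mathcal Rg=\sum_{a<b\le n}r_{ab}P_aP_bg-n\sum_{a\le n}r_{a,n+1}m_{n+1}P_ag+\frac{n(n+1)}2r_{n+1,n+2}m_{n+1}m_{n+2}\,g,$$

and $\mathcal A=\beta^2(r_*\mathcal D+\mathcal R)$. On multilinear polynomials, $\mathcal A$ is the operator of Talagrand's cavity formula for the SK model.

THEOREM 2.2. *Let $\|f\|<\infty$, let $F$ be a bounded function of $x_1$, and put $\Phi(s)=\nu_s(Ff(m_1,m_2,\dots))$. For $j=1,2,3$,*

$$\Phi^{(j)}(s)=\sum_{k^1,\dots,k^j}\nu_s\Big(F\,c_{k^1\dots k^j}(m_1,m_2,\dots)\prod_{i\le j}\kappa_{|k^i|}\rho_{k^i}\Big). \tag{9}$$

*The sum runs over multi-indices of even degree $\ge2$. The functions $c$ depend only on $f$, and*

$$\sum_{k^1,\dots,k^j}10^{-|k^1|-\dots-|k^j|}\sup|c_{k^1\dots k^j}|\le2\|f\|. \tag{10}$$

*If $F=1$ and $f$ is a polynomial, the terms in which all the degrees equal $2$ add up to $\nu_s(\mathcal A^jf)$.*

COROLLARY 2.3. *Let $\rho_{(d)}=\int x_1(v)^d\,dv-\pi_d$. Then*

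$$\nu(\rho_{(d)}^2)^{1/2}\le C2^d\omega. \tag{11}$$

*For $F=1$, uniformly in $s$,*

$$\Phi''(s)=O(\|f\|\omega^2),\qquad \Phi'''(s)=O\big(\|f\|(\eta+1/\Delta)\omega^2\big). \tag{12}$$

*If in addition $f$ is a polynomial, then*

$$\Phi^{(j)}(0)=\nu_0(\mathcal A^jf)+O(\|f\|\omega^j/\Delta),\qquad j=1,2. \tag{13}$$

PROOF OF THEOREM 2.2. Differentiating the Poisson weights shows that $\Phi^{(j)}(s)$ is $\Delta^j$ times an alternating sum. Its terms are obtained by adding $j$ independent neighbors, each either true (sign $+$) or dummy (sign $-$).

By linearity, take for $f$ a monomial of degree $p$. Let $I$ consist of the index $1$ and the indices occurring in $f$. For the added neighbors write $z_{ia}=z_i(x_a)$, and set

$$D_a=\sum_{\varepsilon}\frac{1+\varepsilon m_a}2\prod_{i\le j}(1+\varepsilon z_{ia}),\qquad N_a=\sum_\varepsilon\varepsilon\,\frac{1+\varepsilon m_a}2\prod_{i\le j}(1+\varepsilon z_{ia}).$$

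The addition replaces $\langle Ff\rangle_s$ by

$$\Big\langle F\,f\big((N_a/D_a)_a\big)\prod_{a\in I}D_a\Big\rangle_s\,\langle D_1\rangle_s^{-|I|}. \tag{14}$$

Expand (14) in powers of the $z_{ia}$, writing each power $\langle D_1-1\rangle_s^l$ as an average over $l$ new replicas.

To bound the coefficients, replace each of them by the supremum of its absolute value, and each $z_{ia}$ by $1/10$. With $u=1.1^3$, the series $N_a$ and $D_a$ are then at most $u$. The series $1/D_a$ and $1/\langle D_1\rangle_s$ are at most $1/(2-u)$. After cancellation, (14) has at most $p+1$ factors of each kind. Since $u/(2-u)<2$, the total is at most $2^{p+1}$. This gives (10), and absolute convergence when $|\theta|\le1/10$.

Now average over the $i$th added neighbor. For the monomial $\prod_az_{ia}^{k_a}$, the difference between the true and dummy averages, multiplied by $\Delta$, is $\kappa_{|k|}\rho_k$. It vanishes if $|k|$ is zero or odd. This proves (9).

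For the last assertion, use

$$(1+zm)g(m\oplus z)=g+z\big(mg+(1-m^2)g'\big)+\tfrac12z^2(1-m^2)^2g''+\cdots$$

in each replica, and $(1+w)^{-n}=1-nw+\frac{n(n+1)}2w^2-\cdots$ for the denominator. For one added neighbor, the part of degree two is $\mathcal A$. Adding the neighbors one after another gives $\mathcal A^j$. $\square$

PROOF OF COROLLARY 2.3. If the new spin has $n$ neighbors, then $Z(x)\ge2(1-L^2/\Delta)^{n/2}$. By the symmetry of $\theta$, the average of $Z(x_1)Z(x_2)$ over the couplings is at most $4e^{2h}(1+L^2/\Delta)^n$. Averaging over $n$ gives

$$\nu_s(W)\le C\nu(W)\qquad\text{for every function }W\ge0\text{ of two replicas.} \tag{15}$$

Let $\Omega=\omega+\sup_d2^{-d}\nu(\rho_{(d)}^2)^{1/2}$, which is finite. Let $|k|=d$, and fix $b$ with $k_b>0$. The polynomial $\prod_ax_a^{k_a}-\sum_a(k_a/d)x_a^d$ vanishes on the diagonal, together with its gradient. On the cube it is therefore at most $d^2\sum_{a:k_a>0}(x_a-x_b)^2$ in absolute value. Since $\int(x_a-x_b)^2dv=2(r_*-r_{ab})$, (15) gives

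$$\nu_s(\rho_k^2)^{1/2}\le C2^{|k|}\Omega,\qquad\text{and}\qquad \nu_s(\rho_k^2)^{1/2}\le C\omega\ \text{ if }|k|=2. \tag{16}$$

Take $F=\rho_{(d)}$ and $f=m_1^d-\pi_d$. Then $\Phi(0)=0$, and $\Phi(1)=\nu(F^2)$ by (7). By (8)–(10), (15), (16) and the Schwarz inequality,

$$|\Phi'(s)|\le C2^d\nu(F^2)^{1/2}(\omega+\Omega/\Delta).$$

Hence $\Omega\le C(\omega+\Omega/\Delta)$, so $\Omega\le C\omega$. This is (11).

For (12) and (13), bound the first two factors $\rho$ in (9), or the only one, by (16). Bound a third factor by $\eta$ if its degree is $2$, and by $2$ otherwise. By (8), the terms containing a degree $\ge4$ gain a factor $1/\Delta$. $\square$

**3. Tools.** We need three results.

PROPOSITION 3.1. *Along a regular sequence, $\pi$ converges weakly to the law of $T$. Eventually the limit in (3) exists, and there is a real power series $\psi$ with*

$$K\psi=\lambda\psi,\qquad \|\psi-1\|=o(1),\qquad \lambda=\alpha+o(1).$$

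PROPOSITION 3.2. *To each model one can attach an admissible $G$ such that*

$$\liminf_NF_N\ge E\log\langle Z(x_1)\rangle-E\log\Big\langle\prod_{j\le n'}\big(1+\theta_jx_1(v_j)x_1(v_j')\big)\Big\rangle. \tag{17}$$

*Here $Z$ is taken at $s=1$, $n'$ is Poisson with mean $\Delta/2$, and the labels are independent and uniform. Along a regular sequence with $\alpha\le1$, these measures satisfy $\eta\to0$.*

LEMMA 3.3. *Suppose that $\alpha\le1$. Let $X_q=Y$ and $dX_t=\beta^2\tanh X_t\,dt+\beta\,dW_t$, where $W$ is an independent Brownian motion. Then $E\tanh^2X_t<t$ for $q<t\le1$. If $\alpha=1$, then also $E[U^2(1-3T^2)]>0$.*

An inequality of this kind is at the heart of replica symmetry for the SK model [9]; we include a proof because we need its strict form. Proposition 3.2 and Lemma 3.3 are admitted for now and proved in Appendix B.

PROOF OF PROPOSITION 3.1. The sum in (2) is a symmetric compound Poisson variable, with jumps $O(\Delta^{-1/2})$ and variance $\beta^2\pi_2+O(1/\Delta)$. By the central limit theorem, every limit point of $\pi_2$ solves the equation defining $q$. The first assertion follows.

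As series in $x$, we have $\|m\oplus\theta x-m\|\le C|\theta|$. Hence, for large $\Delta$,

$$\|m\oplus\theta x\|\le3/2,\qquad \|(m\oplus\theta x)^p-m^p\|\le C|\theta|2^p. \tag{18}$$

Let $K_0\varphi$ be the constant function $\beta^2\int(1-m^2)^2\varphi\,d\pi$. By (18), $K-K_0$ has operator norm $O(\Delta^{-1/2})$.

The operator $K_0$ has rank one and bounded norm. Its nonzero eigenvalue, with eigenvector $1$, tends to $\alpha>0$. Perturbation of a simple isolated eigenvalue gives a real eigenpair $(\lambda',\psi)$ of $K$ with $\lambda'\to\alpha$ and $\|\psi-1\|\to0$. Eventually $1/2\le\psi\le2$ on $[-1,1]$. Since $K$ preserves positivity, $K^n1/\lambda'^n$ lies between $1/4$ and $4$. Thus $\lambda'=\lambda$. $\square$

**4. Variance of a magnetization across states and Taylor's formula.** In Sections 4 and 5 we fix a regular sequence, and admissible measures along it such that $\eta\to0$. Put

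$$f_0=m_1^2-m_1m_2.$$

PROPOSITION 4.1. *We have*

$$(1-\alpha)r_*+2\beta^2E(T^2U)\,\bar r=o(\omega). \tag{19}$$

THEOREM 4.2. *There is a number $V$ with $\frac12(r_*-\bar r)\le V\le2(r_*-\bar r)$ such that*

$$(1-\lambda)V=\tfrac12\nu_0(\mathcal A^2f_0)+o(\omega^2). \tag{20}$$

REMARK 4.3. At fixed $\Delta$, $\omega$ could be arbitrarily small, so an error $O(\omega/\Delta)$ in (20) would be too large. This is why the exact eigenfunction $\psi$ is needed.

PROOF OF PROPOSITION 4.1. Take $f=m_1^2$ and $F=1$, so that $\Phi(1)-\Phi(0)=r_*$. We have $\mathcal Df=(1-m_1^2)^2$ and

$$\mathcal R(m_1^2)=-r_{12}(2m_1-m_1^3)m_2+r_{23}m_1^2m_2m_3. \tag{21}$$

Therefore

$$\nu_0(\mathcal Af)=\beta^2r_*\int(1-m^2)^2d\pi-2\beta^2\bar r\int m^2(1-m^2)\,d\pi .$$

By (12) and (13), this equals $r_*+O(\omega/\Delta+\omega^2)$. Now apply Proposition 3.1. $\square$

PROOF OF THEOREM 4.2. For a series $\varphi(x,y)$ of finite norm, put

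$$\mathcal E(\varphi)=E\int_0^1\big\langle\varphi\big(x_1(v),\langle x_1(v)\rangle\big)\big\rangle\,dv .$$

Let $f$ be obtained from $\varphi$ by replacing $x^py^l$ by $m_1^pm_2\cdots m_{l+1}$. Then $\|f\|=\|\varphi\|$, and with $F=1$,

$$\Phi(s)=E\big\langle\varphi(m_1,\langle m_1\rangle_s)\big\rangle_s,\qquad\Phi(1)=\mathcal E(\varphi).$$

Suppose that $\varphi$ vanishes on the diagonal. Then $\Phi(0)=0$, and a dummy neighbor contributes nothing to $\Phi'(0)$.

Add one true neighbor at $s=0$, and write $x=x_1(v)$ and $y=\langle x_1(v)\rangle$. The measure $G$ is tilted by $(1+\theta mx)/(1+\theta my)$. The variable $m_1$ becomes $m\oplus\theta x$, and its tilted mean is $m\oplus\theta y$. Hence $\Phi'(0)=\mathcal E(\mathcal L\varphi)$, where

$$\mathcal L\varphi(x,y)=\Delta E\Big[\frac{1+\theta mx}{1+\theta my}\,\varphi(m\oplus\theta x,\,m\oplus\theta y)\Big].$$

Taylor's formula and (12) give

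$$\mathcal E(\varphi)=\mathcal E(\mathcal L\varphi)+\tfrac12\Phi''(0)+o(\omega^2)\|\varphi\|,\qquad \Phi''(0)=O(\|\varphi\|\omega^2). \tag{22}$$

The operator $\mathcal L$ preserves the order of vanishing on the diagonal. Indeed,

$$m\oplus\theta x-m\oplus\theta y=\frac{\theta(1-m^2)(x-y)}{(1+\theta mx)(1+\theta my)},$$

so $\mathcal L((x-y)^p\chi)=(x-y)^p\mathcal L_p\chi$, with

$$\mathcal L_p\chi=\Delta E\Big[\frac{\theta^p(1-m^2)^p\,\chi(m\oplus\theta x,m\oplus\theta y)}{(1+\theta mx)^{p-1}(1+\theta my)^{p+1}}\Big].$$

(a) *Order three.* By (18), the substitution in $\chi$ does not increase its norm. Thus $\|\mathcal L_3\chi\|\le C\Delta^{-1/2}\|\chi\|$. Let $M_3$ be the supremum of $|\mathcal E((x-y)^3\chi)|$ over $\|\chi\|\le1$, which is finite. By (22), $M_3\le C\Delta^{-1/2}M_3+C\omega^2$. Hence

$$M_3\le C\omega^2. \tag{23}$$

(b) *Order two.* Take $\varphi=(x-y)^2\psi(y)$ and $V=\mathcal E(\varphi)$. Since $\mathcal E((x-y)^2)=r_*-\bar r$, the stated bounds on $V$ hold. In $\mathcal L_2\psi$, use

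$$\frac1{1+\theta mx}=\frac1{1+\theta my}-\frac{\theta m(x-y)}{(1+\theta mx)(1+\theta my)}.$$

The first term gives exactly $K\psi(y)=\lambda\psi(y)$. The second gives $(x-y)\chi_0$, with $\|\chi_0\|=O(\Delta^{-1/2})$. By (23),

$$\mathcal E(\mathcal L\varphi)=\lambda V+o(\omega^2).$$

Finally, replacing $\psi$ by $1$ changes $\Phi''(0)$ by $o(\omega^2)$, by (12) and Proposition 3.1. For $\psi=1$ we have $\Phi(s)=\nu_s(f_0)$. Relations (13) and (22) now give (20). $\square$

**5. Evaluation of the second derivative.** The main result of this section is the following.

THEOREM 5.1. *If $\lambda\le1$ along the sequence, then eventually $\omega=0$.*

It rests on a computation.

PROPOSITION 5.2. *We have*

$$\tfrac12\nu_0(\mathcal A^2f_0)=-\beta^4\Big(r_*^2\,E[U^2(1-3T^2)]+2\nu(r_{12}^2)\,E[T^2U^2]\Big)+O(|\bar r|\omega)+o(\omega^2). \tag{24}$$

The two coefficients are the quantities $w_1-w_2$ and $w_2$ of the physicists' cubic expansion (see [16]).

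PROOF OF PROPOSITION 5.2. Expand $(r_*\mathcal D+\mathcal R)^2$. The two mixed terms contain $r_*$ and one off-diagonal overlap, so they contribute $O(|\bar r|\omega)$. Also,

$$\mathcal D^2f_0=(1-m_1^2)^2(6m_1^2-2),$$

which gives the first term of (24).

It remains to compute $\nu_0(\mathcal R^2f_0)$. Let $g$ be a fixed polynomial in $m_1,\dots,m_n$ with constant coefficients, and let $e\subset\{1,\dots,n\}$ be a pair. Put $w_{ab}=1,\frac12,\frac13$ according as $\{a,b\}$ has $2$, $1$ or $0$ elements in $e$. By (6),

$$\nu(r_er_{ab})=w_{ab}\,\nu(r_{12}^2)+O(\bar r^2).$$

One checks directly that

$$\sum_{b\le n,\,b\ne a}w_{ab}=nw_{a,n+1}\quad(a\le n),\qquad \sum_{a\le n}w_{a,n+1}=\frac{n+1}3 .$$

Substitute $P_a=m_a+(1-m_a^2)\partial_a$ in $\mathcal R(r_eg)$ and set all the $m_a$ equal. These identities cancel every term with fewer than two derivatives. What remains is

$$\nu_0(\mathcal R(r_eg))=\nu(r_{12}^2)\int(1-m^2)^2\,\Lambda_e(g)\,d\pi+O(\bar r^2),$$

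where $\Lambda_e(g)=\sum_{a<b}w_{ab}\,\partial_a\partial_bg(m,\dots,m)$.

For the two terms of (21), the sum of the $\Lambda$'s is

$$-(2-3m^2)+3m^2=-2+6m^2.$$

Up to relabeling the replicas,

$$\mathcal R(m_1m_2)=r_{12}-4r_{13}m_2m_3+3r_{34}m_1m_2m_3m_4,$$

and the corresponding sum is

$$0-4\cdot\tfrac12+3\big(1+4\cdot\tfrac12+\tfrac13\big)m^2=-2+10m^2.$$

Subtracting, we obtain

$$\nu_0(\mathcal R^2f_0)=-4\nu(r_{12}^2)\int m^2(1-m^2)^2d\pi+O(\bar r^2).$$

Proposition 3.1 completes the proof. $\square$

PROOF OF THEOREM 5.1. Suppose that $\omega>0$ along a subsequence. By Proposition 3.1, $\alpha\le1$.

(a) *The case $\alpha=1$.* Relation (19) gives $\bar r=o(\omega)$. By Lemma 3.3, both expectations in (24) are positive. The right side of (20) is therefore eventually at most $-c\omega^2$, for some $c>0$. Its left side is nonnegative, a contradiction.

(b) *The case $\alpha<1$.* Now $1-\lambda$ is bounded away from zero, so (20) and (24) give $r_*-\bar r=O(\omega^2)$. Then (19) gives $r_*=o(\omega)$. Since $0\le r_*-r_{12}\le2\eta$,

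$$\nu(r_{12}^2)\le2r_*^2+4\eta(r_*-\bar r)=o(\omega^2).$$

Thus $\omega^2=o(\omega^2)$, again a contradiction. $\square$

**6. The phase boundary.** We now prove Theorem 1.1. Its last assertion is contained in Proposition 3.1.

*Uniqueness of $\pi$.* Let $\pi'$ be a second solution along a regular sequence. Let $G$ be the point mass at a state whose law is $\pi'$. This $G$ is admissible, and $\eta=|\pi_2'-\pi_2|\to0$ by Proposition 3.1. Here $r_*=\bar r$ and $\omega=\sqrt2|r_*|$.

Gaussian integration by parts gives

$$q\big(\alpha-2\beta^2E(T^2U)\big)=E[(Y-h)TU]<E(T^2)=q,$$

because $YTU<T^2$ a.s. and $E(TU)\ge0$. Hence (19) forces $\omega=0$ eventually. By (11), $\pi'=\pi$.

*Proof of* (i). Consider a regular sequence with $\lambda\le1$, so that $\alpha\le1$. Take the measures $G$ of Proposition 3.2. By Theorem 5.1, eventually $\omega=0$.

Then $\int(x_1-x_2)^2dv=0$ a.s., so $G$ is a point mass. By (11), the state carrying it has law $\pi$. The right side of (17) is thus $B(\pi)$. The matching upper bound is recalled in A.1.

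*Proof of* (ii). As Toninelli [19] did for the SK model, we differentiate a one-step replica symmetry breaking bound at the value $1$ of its parameter. In this proof the model is fixed, and the constants may depend on it and on the function $\xi$ below.

Let $\xi\ge0$ be bounded, measurable and zero near $\pm1$. For small $\tau$, replace each $y_j$ by $y_j+\tau\xi(y_j)\zeta_j$, where the $\zeta_j$ are independent uniform signs. Let $Z_{\rm v}$ and $Z_{\rm e}$ be the resulting arguments of the two logarithms in $B(\pi)$. By A.1, for $0<\mu<1$,

$$F_N\le B_\mu\overset{\rm def}=\frac1\mu E\log E_\zeta Z_{\rm v}^\mu-\frac\Delta{2\mu}E\log E_\zeta Z_{\rm e}^\mu. \tag{25}$$

Both $Z_{\rm v}$ and $Z_{\rm e}$ are affine in each $\zeta_j$, so $B_1=B(\pi)$. It suffices to find $\xi$ and $\tau$ for which

$$\partial_\mu B_\mu|_{\mu=1}=E\,\mathcal H(Z_{\rm v})-\frac\Delta2E\,\mathcal H(Z_{\rm e})>0,$$

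where $\mathcal H(Z)=E_\zeta[\tilde Z\log\tilde Z]$ and $\tilde Z=Z/E_\zeta Z$.

In both cases $\tilde Z=1+\sum_{S\ne\emptyset}\tau^{|S|}A_S\prod_{j\in S}\zeta_j$, for certain coefficients $A_S$. Expanding $(1+w)\log(1+w)$ to order four gives

$$\mathcal H(Z)=\sum_j\Big(\frac{\tau^2}2A_j^2+\frac{\tau^4}{12}A_j^4\Big)+\frac{\tau^4}2\sum_{i<j}(A_{ij}-A_iA_j)^2+O(C^n\tau^5).$$

Here $n$ is the number of variables, so the remainder is integrable. With derivatives taken in the $y_j$ at $\tau=0$,

$$A_j=\xi(y_j)\,\partial_j\log Z,\qquad A_{ij}-A_iA_j=\xi(y_i)\xi(y_j)\,\partial_i\partial_j\log Z.$$

As a function of $y_j$, $Z_{\rm v}$ is proportional to $1+\theta_jy_jm$, where $m$ is the magnetization produced by the other neighbors. By Mecke's formula and (2), the single sums cancel between the vertex and edge terms.

For finite measures on $(-1,1)$, put

$$Q(\gamma,\gamma')=\Delta\iint E\frac{\theta^2}{(1+\theta yy')^4}\,d\gamma(y)\,d\gamma'(y'),$$

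and define $\gamma K$ by $\int\varphi\,d(\gamma K)=\int K\varphi\,d\gamma$. For the edge, the mixed derivative is $\theta(1+\theta y_1y_2)^{-2}$. For the vertex it is $\theta_j(1+\theta_jy_jm)^{-2}\partial_im$. Here $m=m'\oplus\theta_iy_i$, and $m'$ is produced by the neighbors other than $i$ and $j$. With $\gamma=\xi^2\pi$, Mecke's formula for pairs gives

$$\partial_\mu B_\mu|_{\mu=1}=\frac{\tau^4}4\big(Q(\gamma K,\gamma)-Q(\gamma,\gamma)\big)+O(\tau^5). \tag{26}$$

Let $\gamma_n=\sum_{i<n}\lambda^{-i}\pi K^i$. By the proof of Proposition 3.1, its mass lies between $n/4$ and $4n$. Also $\gamma_nK\ge\lambda(\gamma_n-\pi)$. The kernel of $Q$ lies between two positive constants, so

$$Q(\gamma_nK,\gamma_n)-Q(\gamma_n,\gamma_n)\ge c(\lambda-1)n^2-Cn,$$

which is positive for large $n$.

If $m$ and $y$ are independent with law $\pi$, then $m\oplus\theta y$ is the variable in (2) with one extra neighbor. Its law is therefore absolutely continuous with respect to $\pi$. By induction, so is $\gamma_n$.

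Approximate the density of $\gamma_n$ from below by bounded functions $\xi^2$ that vanish near $\pm1$. By monotone convergence, the bracket in (26) is positive for one of them. Taking $\tau$ small, and then $\mu<1$ close to $1$, gives $B_\mu<B(\pi)$. $\square$

## APPENDIX A

We state here the known results used in the proofs.

**A.1. Interpolation bounds** ([5], [15]). For symmetric couplings, $F_N\le B(\pi)$ for every $N$.

More generally, replace the $y_j$ in $B(\pi)$ by $b(y_j,\zeta_j)$, where $b$ is measurable with values in $(-1,1)$ and the $\zeta_j$ are i.i.d. auxiliary variables. Then (25) holds for every $0<\mu<1$.

**A.2. Ghirlanda–Guerra identities** ([13], Chapters 2 and 3). Add to a Hamiltonian an independent centered Gaussian process with covariance

$$N^{3/4}\sum_{p\ge1}4^{-p}t_p^2R_{12}^p,\qquad R_{12}=\frac1N\sum_i\sigma_i^1\sigma_i^2. \tag{27}$$

Suppose that $E|\log Z_N-E\log Z_N|=O(\sqrt N)$, uniformly for $t_p\in[0,3]$. Then the errors in the Ghirlanda–Guerra identities tend to zero on average over independent $t_p$ uniform on $[1,2]$.

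If a random measure on a Hilbert space satisfies these identities, then it satisfies (6). It is also carried by the sphere whose squared radius is the largest point in the support of the overlap.

**A.3. The SK model.** Take $-H_N=\beta(2N)^{-1/2}\sum_{i,j}g_{ij}\sigma_i\sigma_j+h\sum_i\sigma_i$, with $h>0$. The uniqueness of $q$ is the Latała–Guerra lemma (see [17]). For $q\le u\le1$, put

$$P(\mu,u)=\log2+\frac{\beta^2}4\big((1-u)^2-\mu(u^2-q^2)\big)+\frac1\mu E\log E'\cosh^\mu\big(Y+\beta z'\sqrt{u-q}\big),$$

where $E'$ averages over an independent standard Gaussian $z'$. The number $P(1,u)$ does not depend on $u$ and is the RS value.

(S1) If $\alpha\le1$, the limiting free energy is the RS value [9]. The Parisi measure, which is unique [1], is then $\delta_q$.

(S2) If $q_0$ is the smallest point in the support of the Parisi measure and $\epsilon>0$, the expected Gibbs probability of $\{R_{12}\le q_0-\epsilon\}$ is exponentially small in $N$ ([17], Section 14.10; [2]).

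(S3) For $u\ge q$ and $0<\mu<2$, the free energy of two replicas constrained by $R_{12}=u$ is at most $2P(\mu,u)$. This is the Guerra–Talagrand bound ([17], Chapters 13 and 14), with Poisson–Dirichlet parameter $\mu/2$, the same fields for both replicas, and zero Lagrange multiplier.

## APPENDIX B

PROOF OF LEMMA 3.3. Let $T_t=\tanh X_t$, $U_t=1-T_t^2$ and $g(t)=E(T_t^2)$. By Itô's formula, $dT_t=\beta U_t\,dW_t$. Hence

$$g(q)=q,\qquad g'=\beta^2E(U_t^2),\qquad g''=-2\beta^4E[U_t^2(1-3T_t^2)].$$

Put $b=\beta^2q$.

(a) *Suppose that $h\ge b$.* The function $h\mapsto E\cosh^{-2}(h+z\sqrt b)$ decreases on $[0,\infty)$. At $h=b$ it is the minimal mean square error for estimating a uniform sign $\varepsilon$ from $\varepsilon\sqrt b+z$. The best linear estimator has error $1/(1+b)$. Thus $1-q\le1/(1+b)$, that is, $\beta^2(1-q)\le1$. It follows that

$$g'(t)<\beta^2(1-g(t))\le\beta^2(1-q)\le1.$$

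So $g(t)<t$ for $t>q$, and $\alpha=g'(q)<1$.

(b) *Suppose that $h<b$.* Let $p_t$ be the even part of the density of $X_t$, divided by $\cosh$. Then $p_q(x)$ is proportional to $e^{-x^2/2b}\cosh(hx/b)/\cosh x$, which decreases in $|x|$. By Girsanov's formula, $p_t$ is a multiple of a Gaussian convolution of $p_q$, so it also decreases in $|x|$. Chebyshev's association inequality gives

$$\frac{E(U_t^2T_t^2)}{E(U_t^2)}\le\frac{\int\tanh^2x\,\cosh^{-3}x\,dx}{\int\cosh^{-3}x\,dx}=\frac14 .$$

Thus $g''<0$. Since $g'(q)=\alpha\le1$, both assertions follow. $\square$

PROOF OF PROPOSITION 3.2. The construction follows Panchenko [14]. In steps (a)–(d) the model is fixed, and $o(1)$ refers to $N\to\infty$.

(a) *Perturbation.* Add the process (27) to the Hamiltonian. Also multiply the Gibbs weight by a Poisson number, with mean $\sqrt N$, of independent factors

$$\sum_{\varepsilon}e^{h\varepsilon}\prod_{j\le n}(1+\varepsilon\theta_j\sigma_{i_j}), \tag{28}$$

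where $n$ is Poisson with mean $\Delta$ and the $i_j$ are uniform.

These changes alter $E\log Z_N$ by $o(N)$. The Poisson and Gaussian Poincaré inequalities bound the variance of $\log Z_N$ by a constant times $N$. Both facts also hold for the partition function of two replicas restricted to any nonempty subset of $\Sigma_N^2$.

(b) *Comparison of sizes $N$ and $N+1$.* The two systems share a common part on $N$ sites, with a Poisson number of edges of mean $\Delta N^2/(2(N+1))$. The larger system adds a spin whose degree is Poisson with mean $\Delta+o(1)$. The smaller one adds a Poisson number of edges with mean $\Delta/2+o(1)$.

The other differences are negligible. The expected number of loops at the new site, and of factors (28) that differ between the systems, is $o(1)$. The covariances (27) at the two sizes differ uniformly by $o(1)$. By Gaussian interpolation, this changes $E\log Z$ and bounded replica averages by $o(1)$. Moreover, the law of the common part is within $o(1)$ in total variation of that of the $N$-spin system.

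Let $A_N(t)=E\log Z_{N+1}-E\log Z_N$, where $t=(t_p)$. It is bounded, and $\liminf F_N\ge\liminf E_tA_N(t)$. Choose a subsequence attaining the latter limit. By A.2 and Markov's inequality, we can choose $t=t^N$ so that the Ghirlanda–Guerra identities hold in the limit and $A_N(t^N)\le E_tA_N+o(1)$.

Pass to a further subsequence along which the law of the array $(\sigma_i^a)$ of spins and replicas converges. By the Aldous–Hoover theorem, the limit is described by a random measure $G$ on states: given the replicas $x_a$ and i.i.d. uniform labels $v_i$, the spins are independent with means $x_a(v_i)$. Property (a) of Definition 1.4 follows from A.2.

Given the numbers of added edges, the added weights are bounded above and away from zero. Polynomial approximation of the logarithm therefore shows that $A_N(t^N)$ tends to the right side of (17).

(c) *Invariance of the spin array.* Summing out the new spin multiplies the weight of the old spins by one more factor (28). Adding one point to a Poisson variable of mean $\sqrt N$ changes its law by $o(1)$. The arrays at sizes $N$ and $N+1$ therefore have the same limit.

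At size $N+1$, the new site is exchangeable with the old ones. Approximating the normalizing denominators by polynomials, we conclude that the following two arrays, indexed by sites $i\ge0$, have the same law:

- the array generated by $G$;
- the array generated by $Z\,dG/\langle Z\rangle$ at $s=1$, in which site $0$ has means $m_a$ and the sites $i\ge1$ have means $x_a(v_i)$.

(d) *From spins to magnetizations.* Set aside an infinite reservoir of sites $i\ge1$, leaving infinitely many others. For a site $i$ outside the reservoir, average $\sigma_i^b$ over the replicas $b$ that agree with replica $a$ on the first $n$ reservoir sites. Then let $n\to\infty$.

Condition on $G$, the labels and the neighbors of the new spin. By martingale convergence, the limit is the conditional mean of $\sigma_i^a$ given the reservoir spins of replica $a$. These spins determine $x_a\in L^2[0,1]$, by the law of large numbers. The limit is thus $x_a(v_i)$, or $m_a$ at site $0$ of the second array.

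The means are therefore the same function of the spins in both arrays, so the two arrays of means have the same law. The $\rho_k$ are empirical averages over the sites $i\ge1$. This proves (7).

(e) *Smallness of $\eta$.* Consider first the SK model at the limiting parameters, with $\alpha\le1$. Fix $\epsilon>0$ and let $A=\{|R_{12}-q|\ge\epsilon\}$. By Girsanov's and Itô's formulas,

$$\begin{aligned}\partial_\mu P(1,u)&=-\frac{\beta^2}4(u^2-q^2)+E\log\frac{\cosh X_u}{\cosh X_q}-\frac{\beta^2}2(u-q)\\&=\frac{\beta^2}2\int_q^u\big(E\tanh^2X_t-t\big)\,dt .\end{aligned}$$

By Lemma 3.3 this is negative, uniformly for $u\in[q+\epsilon,1]$. Apply (S3) with $\mu$ slightly larger than $1$, and use Gaussian concentration to sum over the at most $N+1$ values of $u$. Together with (S1) and (S2), this gives

$$\limsup_N\frac1NE\log\langle1_A\rangle_{\rm SK}<0. \tag{29}$$

We transfer (29) by the interpolation of [6]. Combine the diluted model of mean degree $s\Delta$ with an SK interaction of strength $\beta\sqrt{1-s}$. Consider the free energy of two replicas restricted to any nonempty set. Write $e^a=\sigma_i^a\sigma_j^a$, with $i,j$ uniform. The Poisson part of the derivative in $s$ is

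$$\frac\Delta2E\log\big\langle1+\theta(e^1+e^2)+\theta^2e^1e^2\big\rangle=\frac{\beta^2}2E\Big[\langle e^1e^2\rangle-\frac12\langle e^1+e^2\rangle^2\Big]+O(1/\Delta).$$

The Gaussian part is the opposite of this main term, minus $\beta^2/2$. Apply this to $A$ and to $\Sigma_N^2$. It follows that $N^{-1}E\log\langle1_A\rangle$ differs between the two models by $O(1/\Delta)$. For the SK model, this quantity is also Lipschitz in $(\beta,h)$, uniformly in $N$.

Far enough along the regular sequence, (29) therefore holds for the diluted model. By (a) it holds for the perturbed model too, and the variance bound gives $\langle1_A\rangle\to0$ in probability. Hence $\eta\le\epsilon+|\pi_2-q|$. Since $\pi_2\to q$ and $\epsilon$ is arbitrary, $\eta\to0$. $\square$

## REFERENCES

[1] AUFFINGER, A. and CHEN, W.-K. (2015). The Parisi formula has a unique minimizer. *Comm. Math. Phys.* **335** 1429–1444.

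[2] CHEN, W.-K. (2017). Variational representations for the Parisi functional and the two-dimensional Guerra–Talagrand bound. *Ann. Probab.* **45** 3929–3966.

[3] COJA-OGHLAN, A., EFTHYMIOU, C., JAAFARI, N., KANG, M. and KAPETANOPOULOS, T. (2018). Charting the replica symmetric phase. *Comm. Math. Phys.* **359** 603–698.

[4] DE ALMEIDA, J. R. L. and THOULESS, D. J. (1978). Stability of the Sherrington–Kirkpatrick solution of a spin glass model. *J. Phys. A* **11** 983–990.

[5] FRANZ, S. and LEONE, M. (2003). Replica bounds for optimization problems and diluted spin systems. *J. Stat. Phys.* **111** 535–564.

[6] GUERRA, F. and TONINELLI, F. L. (2004). The high temperature region of the Viana–Bray diluted spin glass model. *J. Stat. Phys.* **115** 531–555.

[7] HANEN, A. (2007). Un théorème limite pour les covariances des spins dans le modèle de Sherrington–Kirkpatrick avec champ externe. *Ann. Probab.* **35** 141–179.

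[8] KUSUOKA, S. and NAKAJIMA, S. (2026). A quantitative replica-symmetric bound for Sherrington–Kirkpatrick model in the entire de Almeida–Thouless region. arXiv:2608.23413.

[9] LOPATTO, P. (2026). Replica symmetry up to the de Almeida–Thouless line in the Sherrington–Kirkpatrick model. arXiv:2604.11921.

[10] MÉZARD, M. and PARISI, G. (2001). The Bethe lattice spin glass revisited. *Eur. Phys. J. B* **20** 217–233.

[11] OPENAI (2026). The Mézard–Parisi formula for diluted spin glasses. Preprint, github.com/openai/math.

[12] PAGNANI, A., PARISI, G. and RATIÉVILLE, M. (2003). Near-optimal configurations in mean-field disordered systems. *Phys. Rev. E* **68** 046706.

[13] PANCHENKO, D. (2013). *The Sherrington–Kirkpatrick Model.* Springer, New York.

[14] PANCHENKO, D. (2013). Spin glass models from the point of view of spin distributions. *Ann. Probab.* **41** 1315–1361.

[15] PANCHENKO, D. and TALAGRAND, M. (2004). Bounds for diluted mean-fields spin glass models. *Probab. Theory Related Fields* **130** 319–336.

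[16] PARISI, G., RICCI-TERSENGHI, F. and RIZZO, T. (2014). Diluted mean-field spin-glass models at criticality. *J. Stat. Mech.* P04013.

[17] TALAGRAND, M. (2011). *Mean Field Models for Spin Glasses*, Vols. I and II. Springer, Berlin.

[18] THOULESS, D. J. (1986). Spin-glass on a Bethe lattice. *Phys. Rev. Lett.* **56** 1082–1085.

[19] TONINELLI, F. L. (2002). About the Almeida–Thouless transition line in the Sherrington–Kirkpatrick mean-field spin glass model. *Europhys. Lett.* **60** 764–767.

[20] VIANA, L. and BRAY, A. J. (1985). Phase diagrams for dilute spin glasses. *J. Phys. C* **18** 3037–3051.
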